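\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Schlumprecht's space is prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every infinite dimensional complemented subspace of Schlumprecht's space $S$ is isomorphic to $S$. Moreover, the finite dimensional spaces with a $1$-unconditional basis embed uniformly as uniformly complemented subspaces of $S$, and $S^*$ admits a $c_0$ spreading model.
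\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the complemented subspaces of Schlumprecht's space $S$. The space $S$ appeared in \cite{Sc} as the first arbitrarily distortable Banach space, and it was the starting point of the Gowers--Maurey construction \cite{GM1}. Its norm is determined by the equation
\[
\|x\|=\max\Big\{\|x\|_\infty,\ \sup_{l\ge 2}\frac{N_l(x)}{f(l)}\Big\},
\qquad
N_l(x)=\sup_{E_1<\dots<E_l}\sum_{i=1}^l\|E_ix\|,
\]
where $f(l)=\log_2(l+1)$.

An infinite dimensional Banach space is called \emph{prime} if it is isomorphic to each of its infinite dimensional complemented subspaces. A. Pe{\l}czy\'nski \cite{P} showed that $c_0$ and $\ell_p$, $1\le p<\infty$, are prime, and J. Lindenstrauss \cite{L} did the same for $\ell_\infty$. W.T. Gowers and B. Maurey \cite{GM2} found a prime space of a different nature, in which every infinite dimensional complemented subspace has finite codimension.

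Th. Schlumprecht proved that $S$ is complementably minimal: each of its infinite dimensional subspaces contains a copy of $S$ which is complemented in $S$ (see \cite{AS}). For $\ell_p$, this property gives primeness through Pe{\l}czy\'nski's decomposition method, because $\ell_p$ is the $\ell_p$ sum of infinitely many copies of itself. No such description was available for $S$, and the following question has been open since the 1990s.
\begin{enumerate}
\item[{\bf (Q)}] Is the space $S$ prime?
\end{enumerate}
It is stated by D. Kutzarova and P.-K. Lin \cite{KL}, who showed that $S$ is isomorphic to $(\sum_k\oplus\,\ell_\infty^{n_k})_S$ for every sequence $(n_k)$. It is also the subject of the paper \cite{AS} of G. Androulakis and Schlumprecht. They proved that a basic sequence with complemented span in $S$ has a \emph{subsequence} whose span is isomorphic to $S$, and left (Q) open even for complemented block subspaces. F. Baudier and G. Lancien \cite{BL} recently recorded (Q) as unsolved, together with the question whether $S$ is determined by its Lipschitz structure.

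We answer (Q) affirmatively. The proof has two ingredients.

The first is the idea of \emph{simultaneous evaluations}, which we take from the work of S.A. Argyros, I. Deliyanni and A.G. Tolias \cite{ADT} on diagonal operators; they trace it to I. Gasparis \cite{Ga}. In their space $T[(\mathcal A_{n_j},\frac1{m_j})_j]$ one has $m_j=m_1\cdots m_{j-1}$. Consequently a flat functional with $n_1\cdots n_{j-1}$ coordinates equal to $\frac{1}{m_j}$ can be analysed starting from any one of the weights $m_1,\dots,m_{j-1}$, and they show that its norm stays away from zero. This produces a $c_0$ spreading model in the dual. The corresponding functionals on $S$ have small norm, since $f$ is far from multiplicative, and \cite{ADT} leaves open whether $S^*$ has such a spreading model.

After some general estimates in section \ref{sec2}, we obtain simultaneous evaluations in $S$ in section \ref{sec3}. We keep the product structure of the index set, but replace each coordinate by a long flat vector whose length depends on some of the digits of the index. The lengths form a lacunary set, as in \cite{KL}. The outcome is the following statement (Proposition \ref{simul}).

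\begin{proposition}
Let $(m_s)_{s=0}^h$ be positive numbers with $m_s\le m_{s+r}\le f(2^r)m_s$. Then there are $u\in S$ and $u^*\in S^*$ with $u^*(u)=1$ such that, for all $s\le h$ and $y\in S$,
\[
N_{2^s}(u)\le 147\,m_s\qquad\text{and}\qquad m_s|u^*(y)|\le 4N_{2^s}(y).
\]
\end{proposition}

Using such pairs as coordinates, we show that the numbers $m_s$ may be replaced by arbitrary $1$-unconditional norms on $\R^n$ satisfying the same inequalities, with constants independent of $n$ (Theorem \ref{scale}).

The second ingredient, presented in section \ref{sec4}, is a substitute for the infinite sum in the decomposition method. Given a projection $P$ on $S$, we build from $S(\ell_2)$ a space $Z_P$ of sequences of elements of $S$. Both shifts are bounded on $Z_P$, and by Krivine's form of Grothendieck's inequality so is the termwise action of $P$. It follows that $Z_P\simeq P(S)\oplus Z_P$.

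In section \ref{sec5} we state Theorem \ref{scale}, deduce that $Z_P$ is isomorphic to a complemented subspace of $S$, and answer (Q). The proof of Theorem \ref{scale} occupies section \ref{sec6}. Our results are collected below.

\begin{theorem}
Schlumprecht's space $S$ has the following properties.
\begin{enumerate}
\item[(i)] The spaces $S$ and $S^*$ are prime.
\item[(ii)] Every Banach space Lipschitz homeomorphic to $S$ is isomorphic to $S$.
\item[(iii)] If $(X_d)_d$ are nonzero finite dimensional spaces with $1$-unconditional bases, then $(\sum_d\oplus X_d)_S$ is isomorphic to $S$.
\item[(iv)] Some block sequence in $S^*$ generates a $c_0$ spreading model.
\end{enumerate}
\end{theorem}

The argument depends on the particular norm of $S$. It does not decide the more general question, raised in \cite{CKKM}, whether all complementably minimal spaces are prime.

\section{The space $S$ and the norms $N_l$}\label{sec2}

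In this section we fix the notation, list the results on $S$ that we quote, and prove the inequality behind all our upper estimates.

\begin{notation}
Scalars are real, and $\simeq$ denotes linear isomorphism. The unit vectors of $c_{00}$ are $(e_n)$ and the coordinate functionals are $(e_n^*)$. For $E,F\subset\N$ we write $E<F$ if every element of $E$ is smaller than every element of $F$. The restriction of $x$ to $E$ is $Ex$, and $\#E$ is the cardinality of $E$. Vectors $(y_t)$ are \emph{successive} if they are supported on finite intervals $F_1<F_2<\cdots$; some of them may be zero. For such vectors we put $y_J=\sum_{t\in J}y_t$.

We set $f(x)=\log_2(x+1)$ for $x\ge1$ and $f(x)=1$ for $0<x<1$. The functions $f(x)$ and $x/f(x)$ are nondecreasing, $f(x)\le x$ for $x\ge 1$, and
\[
f(xy)\le f(x)f(y),\qquad f(xy)\le f(x)+f(y)\qquad (x,y>0).
\]
\end{notation}

\begin{definition}
Let $K$ be the smallest subset of $c_{00}$ which contains all $\pm e_n^*$ and contains $\frac1{f(l)}(\phi_1+\dots+\phi_r)$ whenever $l\ge2$, $1\le r\le l$ and $\phi_1,\dots,\phi_r\in K$ are successive. The space $S$ is the completion of $c_{00}$ under $\|x\|=\sup_{\phi\in K}\phi(x)$. For $l\ge1$ we set
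\[
N_l(x)=\sup\sum_{i=1}^l\|E_ix\|,\qquad \|x\|_l=\frac{N_l(x)}{f(l)},
\]
where the supremum is over all intervals $E_1<\dots<E_l$, possibly empty.
\end{definition}

Each $\phi\in K$ has a finite tree $(\phi_a)$. The root carries $\phi$ and the terminal nodes carry functionals $\pm e_n^*$. For any other node $a$ we have $\phi_a=\frac1{f(l_a)}\sum_b\phi_b$, where $b$ runs over the children of $a$. These are at most $l_a$ in number and carry successive functionals.

\begin{remark}\label{elem}
The norms $N_l$ are $1$-unconditional and invariant under spreading of the coordinates, and $N_1=\|\cdot\|$. For $p\ge q$ and all $l$,
\[
N_q\le N_p\le \frac pq\,N_q,\qquad N_{lq}\le f(l)N_q .
\]
For the second inequality keep the $q$ largest of $p$ terms, and for the third divide $lq$ intervals into $q$ consecutive groups. In particular $\|x\|_l\le\|x\|$. Also $N_l(x)\le\|x\|_{\ell_1}$, with equality when $l\ge\#\supp x$.
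\end{remark}

We shall use the following known results. Part (a) is from \cite{Sc}. Parts (b) and (c) are Theorem 2.1 and Lemma 3.3 of \cite{AS}.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] The space $S$ is reflexive, and $\|\sum_{i=1}^ne_i\|=n/f(n)$.
\item[(b)] Every infinite dimensional closed subspace of $S$ contains a subspace isomorphic to $S$ and complemented in $S$.
\item[(c)] The norm defined on $c_{00}$ by
\[
\tn{x}=\max\Big\{\|x\|_\infty,\ \sup_{l\ge3,\ E_1<\dots<E_l}\frac1{f(l/2)}\sum_{i=1}^l\tn{E_ix}\Big\}
\]
satisfies $\|x\|\le\tn{x}\le C_0\|x\|$ for some constant $C_0$.
\end{enumerate}
\end{theorem}

The proof of the next proposition is a variant of the familiar splitting of block vectors along the tree of a functional (see \cite{AD} and the last section of \cite{ADT}).

\begin{proposition}[The basic inequality]\label{basic}
Let $(y_t)_{t=1}^n$ be successive vectors and let $\Phi$ be a nonnegative function on the nonempty subintervals of $\{1,\dots,n\}$. Suppose that
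\begin{equation}\label{major}
\sum_{i=1}^r\Phi(J_i)+\sum_{t\in A}N_{q_t}(y_t)\le f(l)\,\Phi(J)
\end{equation}
whenever $J_1,\dots,J_r$ and $\{t\}$, $t\in A$, are pairwise disjoint subintervals of $J$, and the integers $r\ge0$, $q_t\ge1$, $l\ge1$ satisfy $r+\sum_{t\in A}q_t\le l$. Then $\|y_J\|\le4\Phi(J)$ for every $J$.
\end{proposition}

\begin{proof}[\bf Proof.]
For $l=1$, condition \eqref{major} says that $\Phi$ is monotone and that $\|y_t\|\le\Phi(J)$ for $t\in J$. Let $F_1<\dots<F_n$ be intervals supporting the vectors. Fix $J$ and $\phi\in K$, with a tree $(\phi_a)$. Let $c_a$ be the product of the numbers $1/f(l_b)$ over the strict ancestors $b$ of $a$. We say that $a$ \emph{belongs to} $t$ if $\supp\phi_a\subset F_t$. If the root belongs to some $t$, then $|\phi(y_J)|\le\Phi(J)$. So we assume that it does not, and we put $H=\{t\in J:\phi(y_t)\ne0\}$.

\begin{claim}
For each $t\in H$ we can select a node $a(t)$ and $q_t\ge1$ children of $a(t)$, all belonging to $t$, such that
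\[
|\phi(y_t)|\le4\theta_t,\qquad\text{where }\ \theta_t=\frac{c_{a(t)}}{f(l_{a(t)})}N_{q_t}(y_t).
\]
\end{claim}

\begin{proof}[\bf Proof of the Claim.]
Let $a$ be the node farthest from the root whose support contains $F_t\cap\supp\phi$. Then $\phi(y_t)=c_a\phi_a(y_t)$. If $a$ belongs to $t$, we select $a$ as the only child and let $a(t)$ be its parent.

Otherwise $p\ge2$ children of $a$ have supports meeting $F_t$, and
\[
|\phi(y_t)|\le \frac{c_a}{f(l_a)}N_p(y_t).
\]
Let $q$ be the number of those which belong to $t$. Only the first and the last can fail to do so. If $q\ge1$, then $p\le3q$ and $N_p\le3N_q$, so we take $a(t)=a$ and select these $q$ children.

There remains the case $p=2$, $q=0$. One of the two children, say $b$, satisfies $|\phi(y_t)|\le2c_b|\phi_b(y_t)|$, and its support extends beyond $F_t$ on one side only. Let $a'$ be the node farthest from the root whose support contains $F_t\cap\supp\phi_b$. If $a'$ belongs to $t$, we select it and let $a(t)$ be its parent. If not, then $p'\ge2$ children of $a'$ meet $F_t$, and at least $p'-1$ of them belong to $t$. Since $N_{p'}\le2N_{p'-1}$, we may take $a(t)=a'$ and $q_t=p'-1$.
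\end{proof}

For a node $a$, let $H_a$ consist of those $t\in H$ for which $a(t)$ is $a$ or a descendant of $a$. When $H_a\neq\emptyset$, let $J_a$ be the smallest interval containing $H_a$. We show, by induction towards the root, that
\begin{equation}\label{ind}
\sum_{t\in H_a}\theta_t\le c_a\Phi(J_a).
\end{equation}
Put $A=\{t:a(t)=a\}$ and let $b_1,\dots,b_r$ be the children of $a$ with $H_{b_i}\ne\emptyset$. A child $b$ selected for some $t\in A$ has $H_b=\emptyset$, because all its descendants belong to $t$. Hence $r+\sum_{t\in A}q_t\le l_a$.

For each $t\in H$ pick a point in the support of one of its selected children. These points increase with $t$, and the children of $a$ are successive. So the intervals $J_{b_i}$ and $\{t\}$, $t\in A$, are pairwise disjoint. By the inductive hypothesis, the left side of \eqref{ind} is at most
\[
\frac{c_a}{f(l_a)}\Big(\sum_{i=1}^r\Phi(J_{b_i})+\sum_{t\in A}N_{q_t}(y_t)\Big)\le c_a\Phi(J_a).
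\]
Applying \eqref{ind} at the root and using the Claim, we get $|\phi(y_J)|\le4\Phi(J)$.
\end{proof}

Part (b) below extends the estimate for rapidly increasing sequences in \cite[Theorem 2.4]{AS}, and follows the pattern of its proof.

\begin{proposition}\label{compare}
Let $(x_t)_{t=1}^n$ and $(y_t)_{t=1}^n$ be two sequences of successive vectors, with $y_t$ supported on the nonempty finite interval $F_t$.
\begin{enumerate}
\item[(a)] If $N_l(y_t)\le N_l(x_t)$ for all $l$ and $t$, then $\|\sum_ty_t\|\le4\|\sum_tx_t\|$.
\item[(b)] Let $1\le L_1\le L_2\le\cdots$ satisfy $f(L_{t+1})\ge2^{t+1}\#F_t$. If $N_l(y_t)\le N_l(x_t)$ whenever $l\le L_t$, then $\|\sum_ty_t\|\le12C_0\|\sum_tx_t\|$.
\end{enumerate}
\end{proposition}

\begin{proof}[\bf Proof.]
(a) The function $\Phi(J)=\|x_J\|$ satisfies \eqref{major}.

(b) Let $\mu=\max_t\tn{x_t}$, so that $\|y_t\|\le\|x_t\|\le\mu$. We set
\[
\Psi(J)=\max\big(\tn{x_{J'}}+\tn{x_{J''}}\big),\qquad \Phi(J)=\Psi(J)+\mu\sum_{t\in J}2^{-t},
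\]
where the maximum is over all subintervals $J'<J''$ of $J$, possibly empty. Since $\Phi(J)\le3\tn{\sum_tx_t}$, it suffices to verify \eqref{major}. The case $l=1$ is clear, so let $l\ge2$. Let $t_0$ be the largest $t\in A$ with $L_t<l$, and put $t_0=0$ if there is none.

For $t<t_0$ we have $f(l)\ge2^{t+1}\#F_t$. Hence, for $t\in A$ with $t<t_0$, and for $J_i$ to the left of $t_0$,
\[
N_{q_t}(y_t)\le\mu\,\#F_t\le f(l)\mu2^{-t},\qquad
\Phi(J_i)\le2\mu\,\#J_i\le f(l)\mu\sum_{t\in J_i}2^{-t}.
\]
The index $t_0$, if nonzero, contributes at most $f(l)\tn{x_{t_0}}$.

For $t\in A$ with $t>t_0$ we have $q_t\le l\le L_t$, so $N_{q_t}(y_t)\le N_{q_t}(x_t)$. Put $J''=\{t\in J:t>t_0\}$. These terms, together with the numbers $\Psi(J_i)$ for $J_i\subset J''$, are dominated by the sum of the $\tn{\cdot}$ norms of at most $2l$ successive restrictions of $x_{J''}$. Their total is thus at most $f(l)\tn{x_{J''}}$. The only terms left are $\mu\sum_{t\in J_i}2^{-t}$ for $J_i\subset J''$. Adding everything we obtain \eqref{major}.
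\end{proof}

\section{Simultaneous evaluations in $S$}\label{sec3}

Here we construct a vector whose norms $N_{2^s}$ take prescribed values, up to an absolute constant, together with a single functional witnessing all of them.

\begin{definition}
A sequence $(m_s)_{s=0}^h$ of positive numbers is \emph{admissible} if
\[
m_s\le m_{s+r}\le f(2^r)m_s\qquad(0\le s\le s+r\le h).
\]
Given $h$, we put $T=2^h$. For $0\le s\le h$ we denote by $\D_s$ the partition of $\{1,\dots,T\}$ into $2^s$ intervals of equal length.
\end{definition}

\begin{lemma}\label{average}
Let $(m_s)_{s=0}^h$ be admissible and let $L\in\N$ satisfy $f(L)\ge2T$. Let $(y_t)_{t=1}^T$ be successive vectors such that
\begin{enumerate}
\item[(i)] $N_L(y_t)\le m_h$ for all $t$;
\item[(ii)] $\sum_{t\in J}\|y_t\|_l\le m_s\,\#J$ whenever $l>L$, $0\le s\le h$ and $J\in\D_s$.
\end{enumerate}
Then $N_{2^s}\big(\frac1T\sum_{t=1}^Ty_t\big)\le49\,m_s$ for $0\le s\le h$.
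\end{lemma}

\begin{proof}[\bf Proof.]
For $x>0$ let
\[
\varphi(x)=x\max_{0\le s\le h}\frac{m_s}{f(2^sx/T)}.
\]
Admissibility gives $\varphi(2^{-s}T)=2^{-s}Tm_s$; in particular $\varphi(1)=m_h$. The function $\varphi$ is nondecreasing, $\varphi(x)/x$ is nonincreasing, and $\varphi(x)\le\frac{f(r)}r\varphi(rx)$ for $r\in\N$.

Let $\psi$ be the least concave majorant of $\varphi$ on $(0,\infty)$, and put $\psi(0)=0$. It is nondecreasing. From $\varphi(x')\le(1+x'/x)\varphi(x)$ we get $\varphi\le\psi\le2\varphi$. The concave function $\frac{f(r)}r\psi(rx)$ majorizes $\varphi$, hence also $\psi$. Therefore
\begin{equation}\label{super}
\sum_{i=1}^r\psi(x_i)\le r\,\psi\Big(\frac1r\sum_{i=1}^rx_i\Big)\le f(r)\,\psi\Big(\sum_{i=1}^rx_i\Big).
\end{equation}

We check \eqref{major} for $\Phi(J)=6\psi(\#J)$. If $l\le L$, then $N_{q_t}(y_t)\le\Phi(\{t\})$ by (i), and \eqref{super} applies. Let $l>L$ and choose $s$ with $2^{-s}T\le\#J<2^{1-s}T$. The interval $J$ meets at most three members of $\D_s$, so by (ii)
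\[
\sum_{t\in A}N_{q_t}(y_t)\le f(l)\sum_{t\in J}\|y_t\|_l\le3f(l)\varphi(\#J)\le\tfrac12f(l)\Phi(J).
\]
Also $\sum_i\Phi(J_i)\le T\Phi(J)\le\frac12f(l)\Phi(J)$. Proposition \ref{basic} now gives $\|y_J\|\le24\psi(\#J)$ for all intervals $J$.

Finally let $l=2^s$, so that $l\le T\le L$. In estimating $N_l$ we may assume that the intervals $E_1<\dots<E_l$ cover $\N$. Let $F_1<\dots<F_T$ be nonempty intervals supporting the vectors, and let $J_i=\{t:F_t\subset E_i\}$. Fewer than $l$ indices $t$ lie in no $J_i$, and each of them contributes at most $N_l(y_t)\le\varphi(1)\le\varphi(T/l)$. Thus
\[
\sum_{i=1}^l\Big\|E_i\sum_ty_t\Big\|\le24\,l\,\psi(T/l)+l\,\varphi(T/l)\le49\,Tm_s. \qedhere
\]
\end{proof}

\begin{remark}\label{flat}
A \emph{flat vector of length} $n$ is a vector $z=\frac{f(n)}n\sum_{i\in F}e_i$, where $F$ is an interval with $\#F=n$. It satisfies $\|z\|=1$ and $\|z\|_{\ell_1}=f(n)$. Separating the intervals which contain at most $\sqrt n$ points of $F$ from the others, we get from Theorem \ref{known}(a) that
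\[
N_l(z)\le\frac{f(n)}n\Big(l\sqrt n+\frac n{f(\sqrt n)}\Big)\le \frac{l f(n)}{\sqrt n}+2.
\]
So for fixed $l$ we have $N_l(z)\le3$ as soon as $n$ is large enough.
\end{remark}

\begin{proposition}\label{simul}
Let $(m_s)_{s=0}^h$ be admissible. There are $u,u^*\in c_{00}$, supported as far to the right as we wish, such that $u^*(u)=1$ and
\[
N_{2^s}(u)\le147\,m_s,\qquad m_s|u^*(y)|\le4N_{2^s}(y)\qquad(0\le s\le h,\ y\in S).
\]
\end{proposition}

\begin{proof}[\bf Proof.]
By homogeneity we may assume that $m_0=1$. Let $k_s=\lfloor\log_2m_s\rfloor$ and $\kappa=2^{k_h}$. Then $k_0=0$ and $k_s-k_{s-1}\in\{0,1\}$, so $\kappa\le T$.

For $1\le t\le T$ let $t_1,\dots,t_h$ be the binary digits of $t-1$, the most significant one first. The \emph{colour} of $t$ is the list of those digits $t_s$ for which $k_s>k_{s-1}$. There are $\kappa$ colours. We number them $1,\dots,\kappa$ and write $c(t)$ for the colour of $t$. A member of $\D_s$ is obtained by fixing the first $s$ digits. Therefore
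\begin{equation}\label{colour}
\text{each $J\in\D_s$ carries $\kappa2^{-k_s}$ colours, each of them on $\frac{2^{k_s}}{\kappa}\#J$ points.}
\end{equation}

Using Remark \ref{flat}, choose integers $L_0<n_1<L_1<\dots<n_\kappa<L_\kappa$ such that $f(L_0)\ge3T$, the flat vectors $z$ of length $n_c$ satisfy $N_{L_{c-1}}(z)\le3$, and $f(L_c)\ge Tf(n_c)$. Take intervals $F_1<\dots<F_T$ with $\#F_t=n_{c(t)}$. Let $z_t$ be the flat vector on $F_t$, and set
\[
z_t^*=\frac1{f(n_{c(t)})}\sum_{i\in F_t}e_i^*,\qquad
u=\frac\kappa T\sum_{t=1}^Tz_t,\qquad u^*=\frac1\kappa\sum_{t=1}^Tz_t^*.
\]
Clearly $u^*(u)=1$.

Let $l>L_0$. By the choice of the lengths, $\|z_t\|_l\le1/T$ unless $L_{c(t)-1}<l\le L_{c(t)}$, and the latter happens for at most one colour. By \eqref{colour}, for $J\in\D_s$,
\[
\sum_{t\in J}\|z_t\|_l\le\frac{2^{k_s}}\kappa\#J+\frac{\#J}T\le\frac{2m_s}\kappa\#J.
\]
Also $N_{L_0}(z_t)\le3$ and $\kappa\le m_h$. So Lemma \ref{average} applies to $y_t=\frac\kappa3z_t$, and it gives $N_{2^s}(u)\le147m_s$.

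For a finite set $F$ we have $\|\sum_{i\in F}e_i^*\|\le f(\#F)$. Hence a sum of distinct functionals $z_t^*$ of the same colour $c$ has norm at most $f(Tn_c)/f(n_c)\le2$. By \eqref{colour}, for $J\in\D_s$,
\[
\Big\|\frac1\kappa\sum_{t\in J}z_t^*\Big\|\le2\cdot2^{-k_s}\le\frac4{m_s}.
\]
Thus, for every $s$, the functional $u^*$ is the sum of $2^s$ successive functionals of norm at most $4/m_s$. This proves the second estimate.
\end{proof}

\begin{corollary}
Some block sequence in $S^*$ generates a $c_0$ spreading model.
\end{corollary}

\begin{proof}[\bf Proof.]
For each $h\ge1$ apply Proposition \ref{simul} to $(f(2^s))_{s=0}^h$. We get functionals $u_h^*$, supported on intervals $F_1<F_2<\cdots$, with $\|u_h^*\|\ge1/147$. If $k\le h_1<\dots<h_k$ and $y\in S$, then
\[
\sum_{i=1}^k|u_{h_i}^*(y)|\le\frac4{f(2^k)}\sum_{i=1}^kN_{2^k}(F_{h_i}y)\le\frac{4f(k2^k)}{f(2^k)}\|y\|\le8\|y\|.
\]
Hence $\frac1{147}\max_i|a_i|\le\|\sum_{i=1}^ka_iu_{h_i}^*\|\le8\max_i|a_i|$.
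\end{proof}

\section{The space $Z_P$}\label{sec4}

Throughout this section $P$ is a bounded projection on $S$. We define a space $Z_P$ with an unconditional basis and show that it absorbs $P(S)$.

\begin{notation}
We regard an array $z=(z(n,k))_{n,k\in\N}$ as the sequence $(z_1,z_2,\dots)$ of its rows $z_k=(z(n,k))_n$. Let $X=S(\ell_2)$ be the space of arrays for which the sequence $(\sum_k|z_k|^2)^{1/2}$, formed coordinatewise, belongs to $S$. The norm of this sequence is $\|z\|_X$. For an operator $R$ on $S$ we put $\widehat Rz=(Rz_1,Rz_2,\dots)$. We also put
\[
\sigma z=(0,z_1,z_2,\dots),\qquad\tau z=(z_2,z_3,\dots),\qquad Dz=(2^{-k}z_k)_k.
\]
\end{notation}

Krivine's theorem \cite[Theorem 1.f.14]{LT} states that every bounded operator $R$ between Banach lattices satisfies
\[
\Big\|\Big(\sum_k|Rx_k|^2\Big)^{1/2}\Big\|\le K_G\|R\|\,\Big\|\Big(\sum_k|x_k|^2\Big)^{1/2}\Big\|
\]
for all finite families $(x_k)$, where $K_G$ is Grothendieck's constant. Thus $\widehat R$ is bounded on $X$, with norm at most $K_G\|R\|$.

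The basis of $S$ is shrinking. So we can choose integers $0=n_0<n_1<n_2<\cdots$ such that the projections $\pi_d$ onto the first $n_d$ coordinates satisfy
\begin{equation}\label{blocking}
\|(I-\pi_{d+1})P\pi_d\|\le2^{-d},\qquad\|\pi_dP(I-\pi_{d+1})\|\le2^{-d}\qquad(d\ge1).
\end{equation}
Let $I_d=\{n_{d-1}+1,\dots,n_d\}$, and let $B_d$ be the restriction of arrays to the finite set $\{(n,k):\max\{n,k\}\in I_d\}$.

\begin{definition}
The space $Z_P$ consists of the arrays $z$ for which $(\|B_dz\|_X)_d\in S$ and $Dz\in X$, with the norm
\[
\|z\|_{Z_P}=\Big\|\sum_d\|B_dz\|_X\,e_d\Big\|+\|Dz\|_X.
\]
\end{definition}

This is a Banach space in which the finitely supported arrays are dense. Each map $z\mapsto z_k$ is bounded from $Z_P$ to $S$.

\begin{lemma}\label{bounded}
The operators $\sigma$, $\tau$ and $\widehat P$ are bounded on $Z_P$.
\end{lemma}

\begin{proof}[\bf Proof.]
It is enough to obtain estimates on finitely supported arrays. All three operators are bounded on $X$, and
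\[
D\sigma=\tfrac12\sigma D,\qquad D\tau=2\tau D,\qquad D\widehat P=\widehat PD.
\]
This takes care of the second term of the norm.

Let $V$ be one of the three operators, and let $v_{d'd}$ be the norm of $B_{d'}VB_d$ on $X$. Since $\|B_{d'}Vz\|_X\le\sum_dv_{d'd}\|B_dz\|_X$, it remains to see that the matrix $(v_{d'd})$ acts boundedly on $S$. Its three central diagonals do, because their entries are bounded and the basis is subsymmetric. We show that its other entries are summable.

For $\sigma$ and $\tau$ they vanish. For $\widehat P$, let $d'\ge d+2$. This operator does not mix the rows, and $B_d$ involves only the rows $k\le n_d$. In these rows $B_d$ retains only coordinates $n\le n_{d'-2}$, while $B_{d'}$ retains only coordinates $n>n_{d'-1}$. By \eqref{blocking} and Krivine's theorem, both $v_{d'd}$ and $v_{dd'}$ are at most $K_G2^{2-d'}$. Since $\sum_{d'}d'2^{-d'}<\infty$, the lemma follows.
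\end{proof}

\begin{proposition}\label{absorb}
We have $Z_P\simeq P(S)\oplus Z_P$.
\end{proposition}

\begin{proof}[\bf Proof.]
For $x\in S$ let $\iota x=(x,0,0,\dots)$. Proposition \ref{compare}(a), applied to the vectors $\|I_dx\|e_d$ and $I_dx$, gives
\[
\|\iota x\|_{Z_P}=\Big\|\sum_d\|I_dx\|e_d\Big\|+\tfrac12\|x\|\le5\|x\|.
\]
By Lemma \ref{bounded}, $\widehat P$ is a bounded projection on $Z_P$. Its range $W$ consists of the elements of $Z_P$ with all rows in $P(S)$. The map $z\mapsto(z_1,\tau z)$ is an isomorphism of $W$ onto $P(S)\oplus W$, with inverse $(x,z)\mapsto\iota x+\sigma z$. Adding $\ker\widehat P$ to both sides gives the result.
\end{proof}

\section{The structure of the complemented subspaces of $S$}\label{sec5}

We now state the extension of Proposition \ref{simul} to higher dimensions, whose proof is deferred to the next section. We use it to embed $Z_P$ complementably in $S$ and to answer (Q).

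\begin{definition}
A \emph{scale} on $\R^n$ is a finite sequence $(p_s)_{s=0}^h$ of $1$-unconditional norms such that $(p_s(a))_{s=0}^h$ is admissible for every $a\ne0$.
\end{definition}

\begin{theorem}\label{scale}
There is an absolute constant $C$ with the following property. For every $n$ and every scale $(p_s)_{s=0}^h$ on $\R^n$ there are linear maps $U:\R^n\to c_{00}$ and $Q:S\to\R^n$ such that $QU$ is the identity and, for $0\le s\le h$,
\begin{align}
p_s(Qy)&\le16\,N_{2^s}(y)\qquad(y\in S),\label{lower}\\
N_{2^s}(Ua)&\le C\,p_s(a)\qquad(a\in\R^n).\label{upper}
\end{align}
\end{theorem}

For $h=0$ this says that all finite dimensional spaces with a $1$-unconditional basis, for instance the spaces $\ell_2^n$, are uniformly isomorphic to uniformly complemented subspaces of $S$.

\begin{proposition}\label{sums}
Let $I_1<I_2<\cdots$ be finite intervals. For each $d$ let $X_d$ be a finite dimensional space with a fixed basis, and let $\xi_d:X_d\to[0,\infty)^{I_d}$ be a map whose coordinates are $1$-unconditional seminorms, at least one of them being a norm. Let $Z$ be the completion of the space of finitely nonzero sequences $(a_d)$, $a_d\in X_d$, under the norm $\|\sum_d\xi_d(a_d)\|$. Then $Z$ is isomorphic to a complemented subspace of $S$.
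\end{proposition}

\begin{proof}[\bf Proof.]
By Remark \ref{elem}, $(N_{2^s}\circ\xi_d)_{s=0}^h$ is a scale on $X_d$ for every $h$. We choose inductively increasing numbers $L_d=2^{h_d}$, maps $U_d,Q_d$ and nonempty finite intervals $F_1<F_2<\cdots$.

First take $L_d\ge\#I_d$, with $f(L_d)\ge2^d\#F_{d-1}$ if $d>1$. Then let $U_d,Q_d$ be given by Theorem \ref{scale} with $h=h_d$. After a translation, the range of $U_d$ is supported on a finite interval $F_d>F_{d-1}$. Composing $Q_d$ with the restriction to $F_d$, we may assume that $Q_dy=Q_d(F_dy)$.

Since $N_{2^s}\le N_l\le2N_{2^s}$ for $2^s\le l<2^{s+1}$, we have for all $l\le L_d$
\[
N_l(U_da)\le2C\,N_l(\xi_d(a)),\qquad N_l(\xi_d(Q_dy))\le32\,N_l(F_dy).
\]
The second inequality also holds for $l>L_d$, because its left side is constant for $l\ge\#I_d$. Parts (b) and (a) of Proposition \ref{compare} give, respectively,
\[
\Big\|\sum_dU_da_d\Big\|\le24CC_0\Big\|\sum_d\xi_d(a_d)\Big\|,\qquad
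\Big\|\sum_d\xi_d(Q_dy)\Big\|\le128\|y\|
\]
for finitely nonzero $(a_d)$ and $y\in c_{00}$. So $(a_d)\mapsto\sum_dU_da_d$ and $y\mapsto(Q_dy)_d$ extend to bounded operators $Z\to S$ and $S\to Z$, whose composition is the identity of $Z$.
\end{proof}

\begin{corollary}\label{ZP}
For every bounded projection $P$ on $S$, the space $Z_P$ is isomorphic to a complemented subspace of $S$.
\end{corollary}

\begin{proof}[\bf Proof.]
We use the notation of section \ref{sec4}. For $z\in X_d=B_d(X)$ we set
\[
\xi_d(z)=\|z\|_X\,e_{n_d}+\sum_{n\in I_d}\Big(\sum_{k\le n_d}4^{-k}|z(n,k)|^2\Big)^{1/2}e_n.
\]
These maps satisfy the assumptions of Proposition \ref{sums}. For a finitely supported array $z$ write $\sum_d\xi_d(B_dz)=v+w$, where $v=\sum_d\|B_dz\|_Xe_{n_d}$. Then $\|z\|_{Z_P}=\|v\|+\|Dz\|_X$.

The number $\|w\|$ is the $X$-norm of an array obtained from $Dz$ by deleting some entries $(n,k)$, all of them with $k>n$. Hence
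\[
\|w\|\le\|Dz\|_X\le\|w\|+\sum_n\sum_{k>n}2^{-k}|z(n,k)|\le\|w\|+\|v\|,
\]
where we used that $|z(n,k)|\le\|v\|$. Since $v$ and $w$ have nonnegative coordinates,
\[
\|v+w\|\le\|z\|_{Z_P}\le3\|v+w\|.
\]
Thus $Z_P$ is isomorphic to the space $Z$ of Proposition \ref{sums}.
\end{proof}

\begin{theorem}\label{prime}
The spaces $S$ and $S^*$ are prime.
\end{theorem}

\begin{proof}[\bf Proof.]
Let $Y=P(S)$ be an infinite dimensional complemented subspace of $S$. By Corollary \ref{ZP}, $S\simeq Z_P\oplus W_1$ for some space $W_1$. Proposition \ref{absorb} then gives
\[
S\simeq Y\oplus Z_P\oplus W_1\simeq Y\oplus S.
\]
By Theorem \ref{known}(b), $Y\simeq S\oplus W_2$ for some space $W_2$. Splitting the basis into its odd and even terms shows that $S\simeq S\oplus S$. Hence
\[
Y\simeq S\oplus S\oplus W_2\simeq S\oplus Y\simeq S.
\]
As $S$ is reflexive, every projection on $S^*$ is the adjoint of a projection $P$ on $S$, and its range is isomorphic to $P(S)^*$. So $S^*$ is prime as well.
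\end{proof}

\begin{corollary}
\begin{enumerate}
\item[(a)] If $(X_d)_d$ are nonzero finite dimensional spaces with $1$-unconditional bases, then $(\sum_d\oplus X_d)_S\simeq S$.
\item[(b)] Every Banach space Lipschitz homeomorphic to $S$ is isomorphic to $S$.
\end{enumerate}
\end{corollary}

\begin{proof}[\bf Proof.]
For (a), apply Proposition \ref{sums} with $\xi_d(a)=\|a\|_{X_d}e_d$, and then Theorem \ref{prime}. For (b), we use the theorem of S. Heinrich and P. Mankiewicz \cite{HM} that a Banach space Lipschitz homeomorphic to a separable reflexive space is isomorphic to a complemented subspace of that space. Theorem \ref{prime} again completes the proof. (That (b) would follow from primeness is pointed out in \cite{BL}.)
\end{proof}

\section{The complemented representability of scales in $S$}\label{sec6}

It remains to prove Theorem \ref{scale}. The vector $Ua$ will be an average of $T$ successive copies of $a$, whose coordinates are pairs supplied by Proposition \ref{simul}. We reserve one weight for each member of $\D_s$ and each element of a finite norming set of $p_s$. Every coordinate is then evaluated simultaneously by all the weights that concern it. For an earlier representation of arbitrary unconditional norms, in a space related to $S$, see \cite{OS}.

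\medskip
\noindent{\bf Step 1. A reduction.}
Let $(p_s)_{s=0}^h$ be a scale on $\R^n$. Multiplying all its norms by the same number only rescales $U$ and $Q$, so we may assume that $p_h\le\|\cdot\|_{\ell_1}$. For $h'>h$ the norms
\[
p_s'(a)=\max\Big\{p_{\min\{s,h\}}(a),\ \frac{\|a\|_{\ell_1}}{f(2^{h'-s})}\Big\},\qquad0\le s\le h',
\]
form a scale whose last member is $\|\cdot\|_{\ell_1}$. If $h'$ is large, then $p_s'=p_s$ for $s\le h$. We therefore assume from now on that $p_h=\|\cdot\|_{\ell_1}$, and we put $T=2^h$.

The sequence $p_s(a)$ is nondecreasing in $s$, and $2^{-s}p_s(a)$ is nonincreasing. Hence, for $J\in\D_s$ and $J'\in\D_{s'}$,
\begin{equation}\label{overlap}
\#(J\cap J')\,p_s(a)\le\#J'\,p_{s'}(a),\qquad\|a\|_{\ell_1}\le\#J'\,p_{s'}(a).
\end{equation}

\medskip
\noindent{\bf Step 2. The weights.}
For each $s$ choose a finite set $G_s\subset[0,\infty)^n$ such that
\[
\tfrac12p_s(a)\le\max_{g\in G_s}\sum_{i=1}^ng(i)|a_i|\le p_s(a)\qquad(a\in\R^n).
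\]
Then $g(i)\le p_s(e_i)\le1$ for $g\in G_s$. Enumerate the triples $(s,J,g)$ with $0\le s\le h$, $J\in\D_s$ and $g\in G_s$ as $(s_\lambda,J_\lambda,g_\lambda)$, $1\le\lambda\le\Lambda$. Choose powers of two $L_0<l_1<L_1<\dots<l_\Lambda<L_\Lambda$ with
\[
f(L_0)\ge2nT,\qquad l_\lambda=L_{\lambda-1}^2,\qquad f(L_\lambda)\ge Tf(l_\lambda).
\]
For $x\ge1$ we set
\[
\mu_\lambda(x)=\frac{f(l_\lambda)}{f(l_\lambda/x)}.
\]
This function is nondecreasing, $\mu_\lambda(1)=1$, and $\mu_\lambda(xx')\le f(x)\mu_\lambda(x')$. In particular $\mu_\lambda\le f$. It is at most $2$ on $[1,L_{\lambda-1}]$, and its largest value is $\mu_\lambda(l_\lambda)=f(l_\lambda)$. Consequently
\begin{equation}\label{window}
\mu_\lambda(l)\le\frac{f(l)}T\qquad\text{if }l>L_0\text{ and }l\notin(L_{\lambda-1},L_\lambda].
\end{equation}

\medskip
\noindent{\bf Step 3. The maps.}
Order the pairs $\alpha=(t,i)$, $1\le t\le T$, $1\le i\le n$, lexicographically. Let $\gamma_\lambda(t,i)=g_\lambda(i)$ if $t\in J_\lambda$, and $\gamma_\lambda(t,i)=0$ otherwise. Put
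\[
M_\alpha(x)=\max\Big\{1,\ \max_\lambda\gamma_\lambda(\alpha)\mu_\lambda(x)\Big\}.
\]
Then $M_\alpha(1)=1$, and every initial segment of $(M_\alpha(2^s))_{s\ge0}$ is admissible.

By induction on $\alpha$ we choose powers of two $K_\alpha\ge L_\Lambda$ and pairs $u_\alpha,u_\alpha^*$ supported on successive finite intervals $F_\alpha$. We first take $K_\alpha$ so that
\begin{equation}\label{private}
K_\alpha>K_\beta\quad\text{and}\quad f(K_\alpha)\ge T\|u_\beta\|_{\ell_1}\qquad\text{for all }\beta<\alpha.
\end{equation}
We then apply Proposition \ref{simul} to the numbers $M_\alpha(2^s)$ with $2^s\le K_\alpha$. This gives $u_\alpha^*(u_\alpha)=1$ and
\begin{align}
N_l(u_\alpha)&\le300\,M_\alpha(l)&&(l\le K_\alpha),\label{atomup}\\
\gamma_\lambda(\alpha)f(l_\lambda)|u_\alpha^*(y)|&\le4N_{l_\lambda}(F_\alpha y)&&(\lambda\le\Lambda,\ y\in S).\label{atomlow}
\end{align}
In \eqref{atomup} we passed from powers of two to all $l$ at the cost of a factor $2$. Finally we define
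\[
Ua=\frac1T\sum_{t=1}^T\sum_{i=1}^na_iu_{t,i},\qquad
Qy=\Big(\sum_{t=1}^Tu_{t,i}^*(y)\Big)_{i=1}^n.
\]
Clearly $QU$ is the identity.

\begin{proof}[\bf Proof of inequality \eqref{lower}.]
Fix $s$ and $g\in G_s$. For $J\in\D_s$ let $F_J$ be the smallest interval containing all $F_{t,i}$ with $t\in J$, and let $\lambda$ be the index of $(s,J,g)$. By \eqref{atomlow}, and since $nT\le l_\lambda$,
\[
\sum_{t\in J}\sum_{i=1}^ng(i)|u_{t,i}^*(y)|
\le\frac4{f(l_\lambda)}N_{nTl_\lambda}(F_Jy)
\le\frac{4f(nTl_\lambda)}{f(l_\lambda)}\|F_Jy\|\le8\|F_Jy\|.
\]
The $2^s$ intervals $F_J$ are successive. Summing over $J\in\D_s$ we get
\[
\sum_{i=1}^ng(i)|(Qy)_i|\le8N_{2^s}(y).
\]
Taking the maximum over $g\in G_s$ proves \eqref{lower}.
\end{proof}

\begin{proof}[\bf Proof of inequality \eqref{upper}.]
Let $a\ne0$ and $y_t=\sum_ia_iu_{t,i}$. We verify the assumptions of Lemma \ref{average} for the vectors $y_t/900$, with $m_s=p_s(a)$ and $L=L_0$.

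Since $M_\alpha(L_0)\le2$, inequality \eqref{atomup} gives
\[
N_{L_0}(y_t)\le600\|a\|_{\ell_1}=600\,p_h(a).
\]
So assumption (i) holds.

For (ii) fix $l>L_0$. If $l\in(L_{\lambda-1},L_\lambda]$ for some $\lambda$, put $\gamma=\gamma_\lambda$. If $l>L_\Lambda$, put $\gamma=0$. When $l\le K_\alpha$, it follows from \eqref{window} and \eqref{atomup} that
\begin{equation}\label{single}
\|u_\alpha\|_l\le300\Big(\gamma(\alpha)+\frac1T\Big).
\end{equation}
Among the pairs $\alpha$ with $K_\alpha<l$, all but the last satisfy $\|u_\alpha\|_l\le\|u_\alpha\|_{\ell_1}/f(l)\le1/T$, by \eqref{private}. So \eqref{single} fails for at most one $\alpha$, and for that one we still have $\|u_\alpha\|_l\le\|u_\alpha\|\le300$.

Let $J'\in\D_{s'}$. If $\gamma=\gamma_\lambda$, then by \eqref{overlap}
\[
\sum_{t\in J'}\sum_{i=1}^n\gamma(t,i)|a_i|\le\#(J_\lambda\cap J')\,p_{s_\lambda}(a)\le\#J'\,p_{s'}(a),
\]
and the resulting bound is trivial if $\gamma=0$. Using \eqref{overlap} once more, we conclude that
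\[
\sum_{t\in J'}\|y_t\|_l
\le300\Big(\#J'\,p_{s'}(a)+\frac{\#J'}T\|a\|_{\ell_1}+\|a\|_{\ell_1}\Big)
\le900\,\#J'\,p_{s'}(a).
\]
This is assumption (ii). Lemma \ref{average} now gives \eqref{upper} with $C=49\cdot900$, and Theorem \ref{scale} is proved.
\end{proof}

\end{document}
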